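\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{sectsty}
\usepackage[a4paper,left=2.7cm,right=2.7cm,top=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\sectionfont{\normalsize\centering}
\subsectionfont{\footnotesize\centering}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\X}{\bm{X}}
\newcommand{\Y}{\bm{Y}}
\newcommand{\Z}{\bm{Z}}
\newcommand{\A}{\bm{A}}
\newcommand{\B}{\bm{B}}
\newcommand{\bP}{\bm{P}}
\newcommand{\pf}[1]{\medskip\noindent\underline{Proof of #1:} }

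\begin{document}
\begin{center}
\textbf{\textsf{Existence and non-existence of optimal domains for the first curl eigenvalue}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:} We study the minimisation of the smallest positive curl eigenvalue among smooth compact domains of fixed volume in a Riemannian $3$-manifold. We prove that there is no optimal domain, for any metric and any volume, if the first de Rham cohomology of the ambient manifold vanishes. This settles the existence question in Euclidean space, hyperbolic space, the sphere and the half sphere. For closed manifolds the condition is sharp: if it fails, some metric admits an optimal solid torus.

In Euclidean space we also exclude Lipschitz optimisers. We show that the infimum equals that of the helicity problem of Cantarella, DeTurck, Gluck and Teytel, and that it is attained once domains are replaced by densities. Finally, we prove that no rotationally symmetric smooth domain solves the helicity problem.

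\medskip\noindent\textit{Keywords}: Isoperimetric problems, Curl operator, Beltrami fields, Helicity, Relaxation

\noindent\textit{2020 MSC}: 35P15, 35Q35, 49J45, 49Q10, 58C40, 76W05\par}

\section{Introduction}
Eigenfields of the curl operator describe force-free plasmas and steady flows of an ideal fluid. By Woltjer's principle \cite{W58}, made rigorous in \cite{A74} and, for manifolds with boundary, in \cite{G20}, the first eigenfields minimise the magnetic energy at prescribed helicity. The smallest positive eigenvalue $\lambda_+$ of a domain is thus the least energy needed to store one unit of helicity in it. In analogy with the Faber--Krahn inequality one asks which domain of a given volume makes $\lambda_+$ smallest.

This problem was posed independently by Enciso and Peralta-Salas \cite{EP23} and by Gerner \cite{GDiss}. In \cite{EP23} a class of rotationally symmetric domains in $\R^3$ is shown not to be optimal. Gerner \cite{G23} enlarged this class and proved that $\lambda_+$ is simple on every optimal domain in $\R^3$, in hyperbolic space and in the half sphere, provided such a domain exists. Optimisers are known to exist among convex domains \cite{EGP24} and among domains satisfying a uniform ball condition \cite{Gball}. The unrestricted existence question is recorded as open in the recent paper \cite{HMPS26}.

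An older relative is the helicity problem of Cantarella, DeTurck, Gluck and Teytel \cite{CDGT00}, in which the fields may have non-zero flux through the cross sections of the domain. They proved that a smooth optimal domain must be bounded by tori, and conjectured that there is none. Further restrictions for this problem were obtained in \cite{Gnon}. The two problems have so far been treated as distinct.

Our main result, Theorem \ref{T2}, is that optimal domains for $\lambda_+$ do not exist in any ambient space with vanishing first de Rham cohomology. In particular, the hypothesis of the simplicity theorem of \cite{G23} is never met. Theorem \ref{T3} shows that for closed manifolds this topological condition cannot be weakened.

The proof uses competitors of a different topology. If a field vanishes on an open set, then its vector potential is a gradient on every ball in that set, and can be gauged to zero on a family of balls filling almost all of it. Only the volume of the support of the field therefore matters, and the flux condition can be met at an arbitrarily small cost in volume. An optimal domain must then satisfy the optimality conditions of both problems at once, and these are incompatible. The same observation leads to a relaxed problem, which in $\R^3$ has a solution.

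Several tools are borrowed. The relaxation by fine layers is the classical one of optimal design, see Kohn and Strang \cite{KS86}, and the existence proof follows Lions \cite{L84}. The use of a nowhere vanishing boundary field to constrain the topology comes from \cite{CDGT00}. The metrics in Theorem \ref{T3} are adapted to a contact form as in \cite{CH85,EG00}.

We do not prove the conjecture of \cite{CDGT00} in full. Theorem \ref{T7} establishes it for rotationally symmetric domains, and the case without symmetry remains open.

\section{Main results}
\textbf{Conventions:} We use the setting of \cite{G23}. An \textit{ambient space} $(\cR,g)$ is a connected, oriented, smooth Riemannian $3$-manifold without boundary. By $\Sub_c(\cR)$ we denote its compact, connected, smoothly bounded $3$-dimensional submanifolds, and by $\Sub^V_c(\cR)$ those of volume $V$. We always assume $0<V<\vol(\cR)$. The space $\mathcal V_n(\bar M)$ consists of the fields $\curl\A$ with $\A$ smooth on $\bar M$ and normal to $\partial\bar M$. We write $\X^\flat$ for the $1$-form associated with $\X$, $\X\cdot\Y=g(\X,\Y)$, and $\|\cdot\|_p$ for the $L^p$-norm.

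Let $\mathcal X$ be the space of fields $\X=\curl\A\in L^2(\cR)$ with $\A\in L^2(\cR)$ compactly supported. Extension by zero embeds each $\mathcal V_n(\bar M)$ in $\mathcal X$. The \textit{helicity}
\[
\Hel(\X,\Y):=\int_{\cR}\A\cdot\Y,\qquad \Hel(\X):=\Hel(\X,\X),
\]
is a symmetric bilinear form on $\mathcal X$ which does not depend on the choice of $\A$. Our starting point is the following known result.

\begin{thm}[{\cite{A74}, \cite[Theorem 2.1]{G20}}]\label{T1}
For $\bar M\in\Sub_c(\cR)$ the operator $\curl$ on $\mathcal V_n(\bar M)$ has a smallest positive eigenvalue, given by
\[
\lambda_+(\bar M)=\min\left\{\|\X\|_2^2/\Hel(\X)\ \middle|\ \X\in\mathcal V_n(\bar M),\ \Hel(\X)>0\right\}.
\]
The minimum is attained by the corresponding eigenfields.
\end{thm}

An \textit{optimal domain} is a minimiser of $\lambda_+$ on $\Sub_c^V(\cR)$. Reversing the orientation turns each statement below into one about the largest negative eigenvalue.

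\begin{thm}[Non-existence of optimal domains]\label{T2}
Let $(\cR,g)$ be an ambient space and let $\bar M\in\Sub_c^V(\cR)$ be optimal. Then every component $T$ of $\partial\bar M$ is a torus for which the restriction map $H^1_{dR}(\cR)\to H^1_{dR}(T)$ is non-zero.

In particular, if $H^1_{dR}(\cR)=\{0\}$, there is no optimal domain of any volume. This applies to $\R^3$, hyperbolic space $\mathcal H^3$, the sphere $S^3$ and the half sphere $S^3_+$.
\end{thm}

The theorem concerns global minimisers. It does not address minimality under small smooth deformations, which is also treated in \cite{EP23}. For closed manifolds it has a converse.

\begin{thm}[Closed ambient spaces]\label{T3}
Let $\cR$ be a closed, connected, oriented $3$-manifold. There are a metric $g$ and a volume $0<V<\vol(\cR)$ admitting an optimal domain if and only if $H^1_{dR}(\cR)\neq\{0\}$. In this case the optimal domain can be taken to be a solid torus.
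\end{thm}

Both results come from a formula for the infimum. With the convention $0/0=0$, let
\begin{equation}\label{E1}
\|\X\|_{[V]}^2:=\inf\left\{\int_{\cR}\frac{|\X|^2}{\theta}\ \middle|\ \theta:\cR\to[0,1]\text{ measurable},\ \int_{\cR}\theta\le V\right\}.
\end{equation}
The integrand is jointly convex in $(\X,\theta)$, so $\|\cdot\|_{[V]}$ is a norm. The Cauchy--Schwarz inequality and the choice $\theta=\min\{1,V|\X|/\|\X\|_1\}$ give
\begin{equation}\label{E2}
\max\{\|\X\|_2,V^{-1/2}\|\X\|_1\}\le\|\X\|_{[V]}\le\|\X\|_2+V^{-1/2}\|\X\|_1 .
\end{equation}
We set
\[
\Lambda(V):=\inf\left\{\|\X\|_{[V]}^2/\Hel(\X)\ \middle|\ \X\in\mathcal X,\ \Hel(\X)>0\right\}.
\]

\begin{thm}[Relaxation]\label{T4}
In every ambient space, $\inf\{\lambda_+(\bar M)\mid\bar M\in\Sub_c^V(\cR)\}=\Lambda(V)$.
\end{thm}

The remaining results concern $\cR=\R^3$. For a bounded Lipschitz domain $\Omega$, let $\lambda_+(\Omega)$ be the infimum of $\|\X\|_2^2/\Hel(\X)$ over all $\X=\curl\A$ with $\Hel(\X)>0$ and $\A\in H_0(\curl;\Omega)$, the closure of $C^\infty_c(\Omega,\R^3)$ in the graph norm of $\curl$. For smooth domains this agrees with Theorem \ref{T1} by density.

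\begin{thm}[Lipschitz domains]\label{T5}
Every bounded Lipschitz domain $\Omega\subset\R^3$ of volume $V$ satisfies $\lambda_+(\Omega)>\Lambda(V)$.
\end{thm}

For instance, the optimal convex domains of \cite{EGP24} are beaten by smooth non-convex ones.

Let $\mathcal F$ be the space of divergence-free fields in $L^1(\R^3)\cap L^2(\R^3)$. For $\X\in\mathcal F$ put
\[
\BS(\X)(x):=\int_{\R^3}\X(y)\times\bm\Gamma(x-y)\,dy,\qquad \bm\Gamma(x):=\frac{x}{4\pi|x|^3},\qquad \Hel(\X):=\int_{\R^3}\X\cdot\BS(\X).
\]
The Fourier transform shows that $\BS:\mathcal F\to H^1(\R^3)$ is bounded, with $\curl\BS(\X)=\X$ and $\dv\BS(\X)=0$. On $\mathcal X\subset\mathcal F$ the two definitions of helicity agree.

For a bounded smooth open set $\Omega$, not necessarily connected, let $\nu(\Omega)$ be the infimum of $\|\X\|_2^2/\Hel(\X)$ over all $\X\in\mathcal F$ with $\Hel(\X)>0$ which vanish outside $\Omega$. The helicity problem of \cite{CDGT00} is to minimise $\nu(\Omega)$ subject to $\vol(\Omega)=V$.

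\begin{thm}[Generalised optimisers]\label{T6}
In $\R^3$ the infimum of the helicity problem equals $\Lambda(V)=\Lambda(1)V^{-1/3}>0$. Moreover, there are $\X\in\mathcal F\setminus\{0\}$ and a measurable $\theta:\R^3\to[0,1]$ with
\[
\int_{\R^3}\theta=V,\qquad\int_{\R^3}\frac{|\X|^2}{\theta}=\Lambda(V)\Hel(\X).
\]
\end{thm}

We do not know whether $\theta$ can be chosen to be the indicator function of a set.

\begin{thm}[Rotationally symmetric domains in the helicity problem]\label{T7}
If a bounded smooth open set $\Omega\subset\R^3$ solves the helicity problem, then $\R^3\setminus\bar\Omega$ is connected, and $\Omega$ is not invariant under the rotations about any axis.
\end{thm}

\section{Proof of Theorem \ref{T2} and Theorem \ref{T4}}
\subsection{Perforation and lamination}
In this subsection $\bar N\in\Sub_c(\cR)$, the field $\A$ is smooth with compact support in $\inte\bar N$, and $\X=\curl\A$.

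\begin{lem}[Perforation]\label{L1}
Suppose that $\Hel(\X)>0$ and that $\X$ vanishes on an open set $O\subset\inte\bar N$ with $\vol(\bar N\setminus O)<V<\vol(\bar N)$. Then some $\bar M\in\Sub^V_c(\cR)$ satisfies $\lambda_+(\bar M)\le\|\X\|_2^2/\Hel(\X)$.
\end{lem}

\pf{Lemma \ref{L1}} By Vitali's covering theorem there are finitely many disjoint, small, closed geodesic balls $B_j\subset O$ with $\vol(\bar N\setminus\bigcup B_j)<V$. Shrinking their radii by a common factor, we arrange that $\bar M:=\bar N\setminus\bigcup\inte B_j$ has volume exactly $V$. This is a compact, connected, smoothly bounded domain.

On slightly larger, still disjoint balls in $O$ we have $\A=\nabla f_j$. Let $\chi_j$ be cut-off functions supported in these balls and equal to $1$ near $B_j$. Then $\A-\sum_j\nabla(\chi_jf_j)$ is a vector potential of $\X$ with compact support in $\inte\bar M$. So $\X\in\mathcal V_n(\bar M)$, and Theorem \ref{T1} applies. $\square$

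\begin{lem}[Lamination]\label{L2}
Let $\theta:\bar N\to(0,1]$ be continuous, let $\epsilon>0$, and put $S:=\{\X=0\}\cap\bar N$. There are smooth fields $\A_n$, compactly supported in $\inte\bar N$ and converging uniformly to $\A$, and open sets $O_n\subset\inte\bar N$ on which $\curl\A_n=0$, such that
\[
\limsup_n\|\curl\A_n\|_2^2\le\int_{\bar N}\frac{|\X|^2}{\theta},\qquad\limsup_n\vol(\bar N\setminus O_n)\le\int_{\bar N}\theta+\vol(S)+\epsilon .
\]
\end{lem}

\pf{Lemma \ref{L2}} Near a point outside $S$, the flow box theorem gives coordinates in which the closed form $d\A^\flat$ equals $dy^1\wedge dy^2$. Fix $\sigma>0$. Choose finitely many disjoint closed balls $Q_j\subset\inte\bar N$, each lying in such a chart, which cover $\bar N\setminus S$ up to volume $\sigma$ and on which $\theta$ oscillates by less than $\sigma$. Put $\theta_j:=\max_{Q_j}\theta$. Choose $\chi_j\in C_c^\infty(\inte Q_j,[0,1])$ equal to $1$ on open sets which exhaust $\bigcup Q_j$ up to volume $\sigma$.

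Let $k_j$ be a smooth $1$-periodic function of mean $1$ with $0\le k_j\le1/\theta_j$, which vanishes on an open interval of length $\max\{0,1-\theta_j-\sigma\}$. Let $p_j$ be a periodic primitive of $k_j-1$, and define
\[
\A_n^\flat:=\A^\flat+\frac1n\sum_j\chi_j\,p_j(ny^1)\,dy^2 .
\]
On $Q_j$ we have
\[
d\A_n^\flat=\big(1-\chi_j+\chi_jk_j(ny^1)\big)\,d\A^\flat+\frac1np_j(ny^1)\,d\chi_j\wedge dy^2 .
\]
Now $(1-\chi_j+\chi_jk_j)^2\le1-\chi_j+\chi_jk_j^2$, and the mean of $k_j^2$ is at most $1/\theta_j\le1/\theta$. Since rapidly oscillating periodic functions converge weakly to their means, the first inequality follows.

Let $O_n$ be the interior of the union of the sets $\{\chi_j=1,\ k_j(ny^1)=0\}$. Then $\curl\A_n=0$ on $O_n$, and
\[
\limsup_n\vol(\bar N\setminus O_n)\le\vol(S)+2\sigma+\sum_j(\theta_j+\sigma)\vol(Q_j)\le\vol(S)+\int_{\bar N}\theta+2\sigma\big(1+\vol(\bar N)\big).
\]
It remains to take $\sigma$ small. $\square$

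\subsection{Extremal fields}
By the definition of $\Lambda$,
\begin{equation}\label{E3}
\Lambda(V)\Hel(\Y)\le\|\Y\|_{[V]}^2\qquad\text{for all }\Y\in\mathcal X .
\end{equation}
If $\Y$ vanishes outside a set of volume $V$, then $\|\Y\|_{[V]}=\|\Y\|_2$.

\begin{defn}
Let $K\subset\cR$ be compact with $\vol(K)=V$. A field $\X\in\mathcal X\setminus\{0\}$ is \textit{extremal on $K$} if it vanishes outside $K$ and $\|\X\|_2^2=\Lambda(V)\Hel(\X)$.
\end{defn}

\begin{prop}\label{P1}
Let $\X$ be extremal on $K$, let $\lambda:=\Lambda(V)$, and let $c$ be the essential infimum of $|\X|$ on $K$. Then $c>0$, and there is a field $\B\in L^2_{loc}(\cR)$ with
\[
\curl\B=\lambda\X\text{ on }\cR,\qquad\B=\X\text{ on }K,\qquad|\B|\le c\text{ on }\cR\setminus K .
\]
\end{prop}

\pf{Proposition \ref{P1}} Let $\Y$ be the curl of a smooth compactly supported field, and put $m:=\int_{\cR\setminus K}|\Y|$. Given $c'>c$, choose $F\subset K$ of positive volume on which $|\X|\le c'$. For small $t>0$ define
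\[
\theta_t:=\frac{t|\Y|}{c'}\text{ on }\cR\setminus K,\qquad\theta_t:=1-\frac{tm}{c'\vol(F)}\text{ on }F,\qquad\theta_t:=1\text{ on }K\setminus F .
\]
Then $0\le\theta_t\le1$ and $\int\theta_t=V$. By \eqref{E3},
\[
\lambda\Hel(\X+t\Y)\le\int_{\cR}\frac{|\X+t\Y|^2}{\theta_t}\le\|\X\|_2^2+2t\int_K\X\cdot\Y+2tc'm+O(t^2).
\]
Compare the terms of order $t$, let $c'\searrow c$, and repeat with $-\Y$. This gives
\[
\Big|\lambda\Hel(\X,\Y)-\int_K\X\cdot\Y\Big|\le c\int_{\cR\setminus K}|\Y| .
\]
By the Hahn--Banach theorem, the linear functional on the left equals $\int_{\cR\setminus K}\bm C\cdot\Y$ for some field $\bm C$ with $|\bm C|\le c$. Set $\B:=\X$ on $K$ and $\B:=\bm C$ elsewhere. Then $\int\B\cdot\curl\A'=\lambda\int\X\cdot\A'$ for all test fields $\A'$, that is, $\curl\B=\lambda\X$.

If $c=0$, then $\curl\X=\lambda\X$ and $\dv\X=0$ on all of $\cR$. So $\X$ is a smooth curl eigenfield which vanishes on the non-empty open set $\cR\setminus K$. Unique continuation \cite{AKS62} gives $\X=0$, a contradiction. $\square$

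\subsection{The proofs}
\pf{Theorem \ref{T4}} Theorem \ref{T1} and \eqref{E3} give $\lambda_+(\bar M)\ge\Lambda(V)$ for all $\bar M\in\Sub^V_c(\cR)$.

Conversely, let $\ell>\Lambda(V)$. By mollification and \eqref{E2} there are a smooth compactly supported $\A$ and a function $\theta$ as in \eqref{E1} such that $\X=\curl\A$ satisfies
\begin{equation}\label{E4}
\int\frac{|\X|^2}{\theta}<\ell\,\Hel(\X).
\end{equation}
Choose $\bar N\in\Sub_c(\cR)$ with $\vol(\bar N)>V$ which contains the support of $\A$ in its interior. On $\bar N$ replace $\theta$ by $(1-t)\theta+tV/(2\vol(\bar N))$ with $t$ small, and approximate the result in $L^1$ by continuous functions with the same bounds. We may thus assume that $\theta:\bar N\to(0,1]$ is continuous, that \eqref{E4} holds, and that $\int_{\bar N}\theta+2\epsilon<V$ for some $\epsilon>0$.

We may also assume that $\vol(\{\X=0\}\cap\bar N)<\epsilon$. Indeed, by cutting off $y^1dy^2$ in disjoint coordinate balls we find $\A'$, compactly supported in $\inte\bar N$, whose curl is non-zero on $\bar N$ outside a set of volume less than $\epsilon$. The sets $\{\X+t\curl\A'=0,\ \curl\A'\ne0\}$ are pairwise disjoint, so all but countably many are null. Replace $\A$ by $\A+t\A'$ for a suitable small $t$.

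Now let $\A_n$ and $O_n$ be given by Lemma \ref{L2}, and put $\X_n:=\curl\A_n$. Then
\[
\Hel(\X_n)-\Hel(\X)=\int(\A_n-\A)\cdot(\X_n+\X)\to0 .
\]
For large $n$ we therefore have $\|\X_n\|_2^2<\ell\Hel(\X_n)$ and $\vol(\bar N\setminus O_n)<V$. Lemma \ref{L1} yields $\bar M\in\Sub_c^V(\cR)$ with $\lambda_+(\bar M)<\ell$. $\square$

\pf{Theorem \ref{T2}} Let $\X=\curl\A$ be a first eigenfield of $\bar M$, with $\A$ normal to $\partial\bar M$, and extend both fields by zero. By Theorem \ref{T4}, $\X$ is extremal on $\bar M$. By Proposition \ref{P1} and continuity, $|\X|\ge c>0$ on all of $\bar M$. Since $\X$ is tangent to the boundary, each boundary component $T$ carries a nowhere vanishing vector field and is a torus.

The form $\B^\flat-\lambda\A^\flat$ is closed on all of $\cR$. By de Rham's theorem it equals $\eta+df$, with $\eta$ smooth and closed on $\cR$ and $f\in H^1_{loc}(\cR)$. On $\bar M$ the form $df=\X^\flat-\lambda\A^\flat-\eta$ is smooth up to the boundary, and hence so is $f$. The pullback of $\A^\flat$ under the inclusion $\iota:T\to\bar M$ vanishes, so
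\[
\iota^\#\X^\flat=\iota^\#\eta+d(f|_T).
\]
If $\iota^\#\eta$ were exact, then $\X|_T$ would be the gradient of a smooth function on $T$ and would vanish at its maximum. So $\iota^\#\eta$ is not exact.

The last assertion follows because $V<\vol(\cR)$ forces $\partial\bar M\ne\emptyset$. $\square$

\section{Proof of Theorem \ref{T3}}
The condition is necessary by Theorem \ref{T2}. In this section $\cR$ is closed and $H^1_{dR}(\cR)\ne\{0\}$. We construct a metric for which a given solid torus satisfies the conclusions of Proposition \ref{P1} with a wide margin, and then show that it is optimal.

\subsection{The metric}
Choose a closed $1$-form $\eta$ and an embedded circle on which $\eta$ has period $2\pi$. On a tubular neighbourhood $U$ of the circle we use polar coordinates $(\rho,\vartheta)$ in the normal discs and $z\in\R/2\pi\mathbb Z$ along the circle. Put $s:=\rho^2$. We may assume that $U=\{s<5\}$, that $\mu:=ds\wedge d\vartheta\wedge dz$ is positively oriented and, after adding an exact form, that $\eta=dz$ on $U$. Let
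\[
\bar M:=\{s\le\pi\},\qquad\beta:=\cos s\,dz+\sin s\,d\vartheta,\qquad\Z:=\cos s\,\partial_z+\sin s\,\partial_\vartheta .
\]
Both $\beta$ and $\Z$ are smooth on $U$, with $\beta(\Z)=1$, $i_{\Z}\mu=d\beta$ and $\beta\wedge d\beta=\mu$. Fix a reference metric $g_0$ on $\cR$, with norm $|\cdot|_0$ and volume form $\omega_0$, such that
\begin{itemize}
\item $\omega_0=\mu$ and $g_0(\Z,\cdot)=\beta$ on $\{s\le4\}$,
\item $g_0=ds^2+d\vartheta^2+dz^2$ on $\{2\le s\le4\}$,
\item $|\eta|_0\le1$ outside $\bar M$.
\end{itemize}
For the first condition one rescales a metric on $\ker\beta$ to have area form $d\beta$. For the last one enlarges the metric outside $\{s\le4\}$.

For $0<\delta<1/2$ let $L:=\{|s-\pi|<\delta\}$. Choose a smooth function $\kappa:\cR\to[\delta,2]$ with
\[
\kappa=\delta\text{ on }\bar M\setminus L,\qquad\kappa=2\text{ outside }\bar M\cup L,\qquad\frac{\kappa-1}{s-\pi}\ge\frac1{2\delta}\text{ on }L\setminus\partial\bar M .
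\]
Put $p:=\delta\kappa<1$. Choose a smooth $q$ with $p^2\le q\le p$, such that $q=p$ on $\bar M$ and $q=p^2$ outside $\bar M\cup L$. Define
\[
g:=p^2\beta\otimes\beta+q\,(g_0-\beta\otimes\beta)\text{ on }\{s<4\},\qquad g:=p^2g_0\text{ outside }\bar M\cup L .
\]
This is a smooth metric with volume form $\omega_g=pq\,\omega_0$ and $g\ge p^2g_0$. Symbols without a subscript refer to $g$, and $V:=\vol(\bar M)$.

Define $\B$ by $\B^\flat=\beta$ on $\bar M$ and $\B^\flat=-\eta$ elsewhere. Let $\theta_0$ be the indicator function of $\bar M$, and put $\X_0:=\theta_0\B$. The form $\B^\flat+\eta$ is continuous and vanishes on $\partial\bar M$ and outside $\bar M$. On $\bar M$ we have $\B=\Z/p^2$ and $i_{\B}\omega_g=d\beta$. So $\B^\flat+\eta$ is a potential of $\X_0$, and $\X_0\in\mathcal V_n(\bar M)$ is an eigenfield with eigenvalue $1$. Consequently
\begin{equation}\label{E5}
\lambda_+(\bar M)\le1,\qquad\Hel(\X_0,\X)=\int_{\cR}\B\cdot\X\quad\text{for }\X\in\mathcal X .
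\end{equation}
With $c:=1/\delta$ we have $|\B|=1/p\ge c$ on $\bar M$, and $|\B|\le1/p\le c$ outside $\bar M$. The function $w:=\big|c^2-|\B|^2\big|\,pq$ therefore satisfies
\begin{equation}\label{E6}
w=1-\kappa^2\text{ on }\bar M,\qquad w\ge(\kappa^2-1)\,q/p\text{ outside }\bar M .
\end{equation}

\subsection{Preparing for the proof}
Let $\X\in\mathcal X$ vanish outside a compact set $K$ with indicator function $\theta$. Put
\[
\Y:=\X-\X_0,\qquad D:=\int_{\cR}|\X-\theta\B|^2\,\omega_g+\int_{\cR}|\theta-\theta_0|\,w\,\omega_0 .
\]

\begin{lem}\label{L3}
If $\delta$ is small enough, then $\Hel(\Y)\le D$ for all such $\X$ and $K$ with $\int_{\bar M}\B\cdot\Y=0$.
\end{lem}

\pf{Lemma \ref{L3}} \textit{Step 1: Passing to the reference metric.} For a field $\bm W$ put $\widehat{\bm W}:=pq\bm W$, so that $i_{\bm W}\omega_g=i_{\widehat{\bm W}}\omega_0$. Helicity depends only on this $2$-form. Let $\perp$ denote the $g_0$-orthogonal projection onto $\ker\beta$. Then
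\begin{equation}\label{E7}
|\bm W|^2\omega_g=\Big(\frac pq\,\beta(\widehat{\bm W})^2+\frac1p|\widehat{\bm W}^\perp|_0^2\Big)\omega_0\ \text{ on }\bar M\cup L,\qquad|\bm W|^2\omega_g=\frac1p|\widehat{\bm W}|_0^2\,\omega_0\ \text{ elsewhere}.
\end{equation}
In particular $|\bm W|^2\omega_g\ge|\widehat{\bm W}|_0^2\,\omega_0$.

Let $G:=\curl\Delta^{-1}$ with respect to $g_0$, where $\Delta^{-1}$ is the Green operator of the Hodge Laplacian. Then $\Hel(\Y)=\langle G\widehat\Y,\widehat\Y\rangle$ in $L^2(g_0)$. The operator $G$ is a self-adjoint pseudodifferential operator of order $-1$, with principal symbol $v\mapsto i\xi\times v/|\xi|^2$. Cut off $\Z$ outside $\{s\le4\}$. Since $\Z\cdot(\xi\times\Z)=0$, the scalar operator $\varphi\mapsto g_0(\Z,G(\varphi\Z))$ has order $-2$. Hence
\begin{equation}\label{E8}
|\langle G\bm W,\varphi\Z\rangle|\le C\|\bm W\|_{L^2}\|\varphi\|_{H^{-1}},\qquad|\langle G(\varphi\Z),\varphi\Z\rangle|\le C\|\varphi\|_{H^{-1}}^2 .
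\end{equation}
Here and in the rest of this proof, function space norms refer to $g_0$ and $C$ is independent of $\delta$.

\textit{Step 2: Splitting $\Y$.} Let $k:=\beta(\widehat\B)$ on $L$ and $k:=0$ elsewhere, and put $\B':=\widehat\B-k\Z$. We have:
\begin{itemize}
\item on $\bar M\setminus L$: $\B'=\Z$;
\item on $\bar M\cap L$: $k=1$ and $\B'=0$;
\item on $L\setminus\bar M$: $|k|\le q/p$ and $|\B'|_0=p|\sin s|\le p(s-\pi)$;
\item outside $\bar M\cup L$: $|\B'|_0\le p$.
\end{itemize}
With \eqref{E6}, the properties of $\kappa$ and $q/p\ge p$, this gives
\begin{equation}\label{E9}
|k|\,|s-\pi|\le2\delta w\text{ on }L,\qquad|\B'|_0^2\le\frac{w}{1-\delta^2}\text{ on }\bar M,\qquad|\B'|_0^2\le\delta w\text{ outside }\bar M .
\end{equation}
Write $\widehat\Y=\Y_1+\varphi\Z$, where
\[
\Y_1:=(\widehat\X-\theta\widehat\B)+(\theta-\theta_0)\B',\qquad\varphi:=(\theta-\theta_0)k .
\]
At almost every point of $\bar M$ one of the two terms of $\Y_1$ vanishes. Outside $\bar M$ we use $(a+\sqrt\delta\,b)^2\le(1+\delta)(a^2+b^2)$. From \eqref{E7} and \eqref{E9} we obtain
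\begin{equation}\label{E10}
\|\Y_1\|_{L^2}^2\le(1+\delta)D,\qquad\|\Y_1^\perp\|_{L^2(\bar M)}^2+\|\Y_1\|^2_{L^2(\cR\setminus(\bar M\cup L))}\le C\delta D .
\end{equation}

Since $|\varphi|\le1$, the function $m(\vartheta,z):=\int|\varphi|\,ds$ satisfies $m^2\le4\int|\varphi|\,|s-\pi|\,ds$. By \eqref{E9}, $\|m\|^2_{L^2(T^2)}\le8\delta D$. For $v\in H^1(\cR)$, the function $\sup_{2\le s\le4}|v|$ has $L^2(T^2)$-norm at most $C\|v\|_{H^1}$. Therefore
\begin{equation}\label{E11}
\|\varphi\|_{H^{-1}}^2+\|\varphi\|_{L^1}^2\le C\delta D .
\end{equation}

\textit{Step 3: Compactness.} Suppose that the lemma fails along a sequence $\delta\to0$, so that $\Hel(\Y)>D$. Then $D>0$, since $D=0$ implies $\Y=0$. Along a subsequence, $\Y_1/\sqrt D$ converges weakly in $L^2$ to a field $\Y_\infty$ with $\|\Y_\infty\|_{L^2}\le1$. As $G$ is compact, \eqref{E8} and \eqref{E11} give
\begin{equation}\label{E12}
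\langle G\Y_\infty,\Y_\infty\rangle\ge1 .
\end{equation}

By \eqref{E10}, $\Y_\infty$ vanishes outside $\bar M$ and equals $\psi\Z$ on $\bar M$ for some function $\psi$. By \eqref{E11} it is also the distributional limit of $\widehat\Y/\sqrt D$. So it is divergence-free for $g_0$, and $\int\eta(\Y_\infty)\omega_0=0$. The first property says that $\Z(\psi)=0$. The flow of $\Z$ on the torus $\{s=\mathrm{const}\}$ is irrational for almost every $s$, so a Fourier expansion shows that $\psi=\psi(s)$. The second property and the normalisation $\int_{\bar M}\beta(\widehat\Y)\omega_0=\int_{\bar M}\B\cdot\Y=0$ give
\[
\int_0^\pi\psi\cos s\,ds=0,\qquad\int_0^\pi\psi\,ds=0 .
\]

Define $a(s)$ and $b(s)$ by $a'=-\psi\sin s$, $b'=\psi\cos s$ and $a(\pi)=b(0)=0$. Then also $b(\pi)=0$. The form $a\,dz+b\,d\vartheta$, extended by zero, is bounded and is a potential of $\Y_\infty$. By Wirtinger's inequality,
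\[
\frac{\langle G\Y_\infty,\Y_\infty\rangle}{4\pi^2}=\int_0^\pi(ab'-a'b)=-2\int_0^\pi a'b\le\int_0^\pi(a'^2+b^2)\le\int_0^\pi(a'^2+b'^2)=\frac{\|\Y_\infty\|_{L^2}^2}{4\pi^2}.
\]
In view of \eqref{E12}, equality holds throughout and $\Y_\infty\ne0$. Equality forces $b$ to be a multiple of $\sin s$, so $\psi$ is constant. Since $\psi$ has mean zero, $\Y_\infty=0$. This is a contradiction. $\square$

\subsection{The proof}
\pf{Theorem \ref{T3}} Fix $\delta$ as in Lemma \ref{L3}. Let $K\in\Sub_c^V(\cR)$ and let $\X$ be a first eigenfield of $K$. By \eqref{E5} it suffices to prove that $\|\X\|_2^2\ge\Hel(\X)$.

If $\int_{\bar M}\B\cdot\X\ne0$, rescale $\X$ so that $\int_{\bar M}\B\cdot\Y=0$. By \eqref{E5},
\[
\Hel(\X)=\Hel(\Y)+2\int\B\cdot\X-\int\theta_0|\B|^2 .
\]
Since $\int(\theta-\theta_0)=0$, it follows that
\[
\|\X\|_2^2-\Hel(\X)=\int|\X-\theta\B|^2+\int(\theta-\theta_0)(c^2-|\B|^2)-\Hel(\Y)=D-\Hel(\Y)\ge0 .
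\]
Here we used that $\theta-\theta_0$ and $c^2-|\B|^2$ never have opposite signs.

If $\int_{\bar M}\B\cdot\X=0$, apply Lemma \ref{L3} to $\X_0+t\X$ and the set $K\cup\bar M$. This gives $t^2\Hel(\X)\le t^2\|\X\|_2^2+O(t)$, and we let $t\to\infty$. $\square$

\section{Proof of Theorem \ref{T5}}
We use two standard facts about a bounded Lipschitz domain $\Omega\subset\R^3$. See \cite{JK81,DK87} for (a), \cite{D77,D79} for (b), and \cite{MT99} for domains of arbitrary topology.
\begin{itemize}
\item[(a)] There is $p\in(2,4]$ with the following property. If $h\in H^1(\Omega)$ is harmonic with Neumann datum in $L^p(\partial\Omega)$, then the non-tangential maximal function of $\nabla h$ lies in $L^p(\partial\Omega)$, and consequently $\nabla h\in L^{3p/2}(\Omega)$. Moreover, $\nabla h$ has non-tangential limits almost everywhere. Their normal part is the Neumann datum, and their tangential part is the gradient of $h|_{\partial\Omega}$.
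\item[(b)] Harmonic measure is absolutely continuous with respect to surface measure. A harmonic function with non-tangential maximal function in $L^2(\partial\Omega)$ is the integral of its non-tangential limits against harmonic measure.
\end{itemize}

\begin{lem}\label{L4}
Let $\Omega\subset\R^3$ be a bounded open set with Lipschitz boundary, and let $\X$ be extremal on $\bar\Omega$. Let $\lambda,c,\B$ be as in Proposition \ref{P1}. Then $\bP:=\lambda\BS(\X)$ is continuous, $\B=\bP+\nabla h$ for a locally Lipschitz function $h$ on $\R^3$ which is harmonic in $\Omega$, and $|\X(x)|\to c$ as $x\in\Omega$ tends to $\partial\Omega$.
\end{lem}

\pf{Lemma \ref{L4}} The field $\B-\bP$ is curl-free, so it equals $\nabla h$ with $h\in H^1_{loc}(\R^3)$. Since $\X$ is divergence-free on $\R^3$ and vanishes outside $\Omega$, the function $h$ is harmonic in $\Omega$ with Neumann datum $-\bP\cdot\mathcal N$, where $\mathcal N$ is the outer unit normal. This datum lies in $L^4(\partial\Omega)$ because $\bP\in H^1(\R^3)$. By (a), applied to each component, $\X\in L^{3p/2}$. Hence $\bP\in W^{1,3p/2}_{loc}$ is continuous.

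Outside $\bar\Omega$ we have $|\nabla h+\bP|\le c$, so $h$ is locally Lipschitz there up to the boundary. Write $\partial\Omega$ locally as a graph and shift the graph outwards. On almost every shifted graph, the tangential part of $\nabla h+\bP$ has length at most $c$. This bound passes to the weak-$*$ limit on $\partial\Omega$. By (a), the non-tangential limit of $\X=\nabla h+\bP$ has the same tangential part and no normal part. So its length is at most $c$ almost everywhere.

Fix $x_0\in\partial\Omega$. By (b), $|\nabla h+\bP(x_0)|$ is bounded in $\Omega$ by the harmonic extension of the continuous function $c+|\bP-\bP(x_0)|$. Thus $\nabla h$ is bounded in $\Omega$, and $\limsup_{x\to x_0}|\X(x)|\le c$. Together with $|\X|\ge c$ in $\Omega$, this proves the lemma. $\square$

\pf{Theorem \ref{T5}} The space $\curl H_0(\curl;\Omega)$ is closed in $L^2$ \cite{ABDG98}, and $\BS$ is compact from it to $L^2(\Omega)$. So the infimum $\lambda_+(\Omega)$ is attained by some $\X=\curl\A$, where $\A$ vanishes outside $\Omega$. By \eqref{E3}, $\lambda_+(\Omega)\ge\Lambda(V)$. Suppose that equality holds, so that $\X$ is extremal on $\bar\Omega$.

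We have $\B-\lambda\A=\nabla f$ on $\R^3$ for some $f\in H^1_{loc}$. Outside $\bar\Omega$ this reads $\nabla f=\B=\nabla h+\bP$. In particular $f$ is Lipschitz there up to the boundary. Translate so that $f|_{\partial\Omega}$ attains its maximum at $0$, and put
\[
\Omega_r:=\frac1r\Omega,\qquad f_r(x):=\frac{f(rx)-f(0)}{r},\qquad h_r(x):=\frac{h(rx)-h(0)}{r}+\bP(0)\cdot x .
\]
Along a sequence $r\to0$, the Lipschitz graphs bounding $\Omega_r$ converge locally uniformly to the boundary of a Lipschitz epigraph $\Omega_\infty$. Likewise, $h_r$ converges locally uniformly on $\R^3$ to a function $h_\infty$.

By Lemma \ref{L4}, $h_\infty$ is harmonic in $\Omega_\infty$ with $|\nabla h_\infty|=c$. The identity $\Delta|\nabla h_\infty|^2=2|\nabla^2h_\infty|^2$ for the Euclidean Laplacian shows that $h_\infty(x)=e\cdot x$ on $\bar\Omega_\infty$, where $e$ is a constant vector of length $c$. The divergence-free fields $\X(r\,\cdot)$ converge boundedly and almost everywhere to $e$ times the indicator function of $\Omega_\infty$. Hence $\Omega_\infty$ is invariant under translations in the direction $e$. Since $0\in\partial\Omega_\infty$, also $e\in\partial\Omega_\infty$.

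Choose $x_r\in\partial\Omega_r$ with $x_r\to e$. Outside $\bar\Omega_r$, the gradient $\nabla(f_r-h_r)=\bP(r\,\cdot)-\bP(0)$ tends to zero uniformly on bounded sets. The points $x_r$ can be joined to $0$ through this exterior region by paths of bounded length. Therefore
\[
\lim f_r(x_r)=\lim h_r(x_r)=c^2>0 .
\]
But $f_r\le0$ on $\partial\Omega_r$. This contradiction proves the theorem. $\square$

\section{Proof of Theorem \ref{T6}}
\pf{Theorem \ref{T6}} Let $\X\in\mathcal F$ have compact support. Then $\BS(\X)$ is a gradient outside a large ball, and subtracting a cut-off version of this gradient shows that $\X\in\mathcal X$. So $\nu(\Omega)\ge\Lambda(V)$ whenever $\vol(\Omega)=V$. On the other hand, $\nu(\inte\bar M)\le\lambda_+(\bar M)$. By Theorem \ref{T4} the two infima agree. Scaling gives $\Lambda(V)=\Lambda_1V^{-1/3}$ with $\Lambda_1:=\Lambda(1)$. We have $\Lambda_1>0$ by \eqref{E2} and the boundedness of $\BS$.

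We next show that $\mathcal X$ is dense in $\mathcal F$. Let $\chi_R:=\chi(\cdot/R)$, where $0\le\chi\le1$ is a cut-off function equal to $1$ on $B_1$ and supported in $B_2$. For $\X\in\mathcal F$,
\[
\curl(\chi_R\BS(\X))=\chi_R\X+\nabla\chi_R\times\BS(\X)
\]
belongs to $\mathcal X$ and tends to $\X$ in $L^2$. Testing $\dv\X=0$ with $x_i\chi_R$ gives $\int\X=0$. Hence
\[
\|\nabla\chi_R\times\BS(\X)\|_1\le C\int|\X(y)|\Big(\frac1R\int_{B_{2R}\setminus B_R}|\bm\Gamma(x-y)-\bm\Gamma(x)|\,dx\Big)dy .
\]
The bracket is uniformly bounded and tends to zero for each $y$. So the convergence also holds in $L^1$. By \eqref{E2} and \eqref{E3} we conclude that
\begin{equation}\label{E13}
\Lambda_1\Hel(\Y)\le v^{1/3}\|\Y\|_{[v]}^2\qquad\text{for all }\Y\in\mathcal F,\ v>0 .
\end{equation}

It suffices to treat $V=1$. Choose $\X_n\in\mathcal F$ and $0\le\theta_n\le1$ with
\[
\int\theta_n\le1,\qquad\int\frac{|\X_n|^2}{\theta_n}\le1,\qquad\Lambda_1\Hel(\X_n)\to1 .
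\]
The fields $\BS(\X_n)$ are bounded in $H^1$. They do not tend to zero in $L^3$, because $\Hel(\X_n)\le\|\X_n\|_{3/2}\|\BS(\X_n)\|_3$. By Lions' lemma \cite[Lemma I.1]{L84}, suitable translates of a subsequence have a non-zero weak limit in $H^1$. We may thus assume that $\X_n\rightharpoonup\X\in\mathcal F\setminus\{0\}$ in $L^2$, that $\BS(\X_n)\rightharpoonup\BS(\X)$ in $H^1$, and that $\theta_n\to\theta$ weakly-$*$ in $L^\infty$. By convexity, the integral of $|\X|^2/\theta$ over any ball is lower semicontinuous under this convergence. So
\[
v:=\int\theta\in(0,1],\qquad E:=\int\frac{|\X|^2}{\theta}\in(0,1].
\]

Put $\Y_n:=\X_n-\X$. Then $\Hel(\X_n)=\Hel(\X)+\Hel(\Y_n)+o(1)$, and $\BS(\Y_n)\to0$ in $L^2_{loc}$. Given $\epsilon>0$, let $v':=1-v+\epsilon$ and fix $R$ so large that
\[
\int_{B_R}\theta>v-\epsilon,\qquad\int_{B_R}\frac{|\X|^2}{\theta}>E-\epsilon,\qquad\|(1-\chi_R)\X\|_{[v']}<\epsilon .
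\]
The fields
\[
\Y_n':=\Y_n-\curl(\chi_R\BS(\Y_n))=(1-\chi_R)\X_n-(1-\chi_R)\X-\nabla\chi_R\times\BS(\Y_n)
\]
belong to $\mathcal F$ and satisfy
\[
\Hel(\Y_n)-\Hel(\Y_n')=\int\chi_R\BS(\Y_n)\cdot(\Y_n+\Y_n')\to0 .
\]
Using the restriction of $\theta_n$ to $\R^3\setminus B_R$ in \eqref{E1}, we get $\|(1-\chi_R)\X_n\|^2_{[v']}\le1-E+\epsilon$ for large $n$. Hence $\limsup_n\|\Y_n'\|_{[v']}\le(1-E+\epsilon)^{1/2}+\epsilon$. Apply \eqref{E13} to $\Y_n'$, let $\epsilon\to0$, and then apply \eqref{E13} to $\X$. This gives
\[
1\le\Lambda_1\Hel(\X)+(1-v)^{1/3}(1-E)\le v^{1/3}E+(1-v)^{1/3}(1-E).
\]
The right side is a convex combination of $v^{1/3}\le1$ and $(1-v)^{1/3}<1$. Therefore $E=v=1$ and $\Lambda_1\Hel(\X)=1$. $\square$

\section{Proof of Theorem \ref{T7}}
\pf{Theorem \ref{T7}} By compactness of $\BS$, the infimum $\nu(\Omega)$ is attained by some $\X$. By Theorem \ref{T6} and its proof, $\X$ is extremal on $\bar\Omega$. We rescale $\Omega$ so that $\lambda=1$. By Proposition \ref{P1} and elliptic regularity, every extremal field is smooth on $\bar\Omega$, tangent to $\partial\Omega$ and nowhere zero, and it solves $\curl\X=\X$ in $\Omega$. By Lemma \ref{L4},
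\[
|\X|\ge c\text{ in }\Omega,\qquad|\X|=c>0\text{ on }\partial\Omega .
\]

\textit{The complement is connected.} Since $\nabla_{\X}\X=\frac12\nabla|\X|^2$, on the boundary we have
\[
\X\cdot\nabla_{\X}\mathcal N=-\mathcal N\cdot\nabla_{\X}\X=-\tfrac12\partial_{\mathcal N}|\X|^2\ge0 .
\]
Suppose that $\R^3\setminus\bar\Omega$ has a bounded component. At a point of its boundary farthest from the origin, the form $v\mapsto v\cdot\nabla_v\mathcal N$ is negative definite. This contradicts $\X\ne0$.

\textit{Reduction to a scalar problem.} Suppose now that $\Omega$ is invariant under rotations about the $z$-axis, with generator $\bm R=(-y,x,0)$. The extremal fields, together with $0$, are the null space of the non-negative quadratic form $\|\cdot\|_2^2-\Hel$ on the fields in $\mathcal X$ vanishing outside $\Omega$. They therefore form a rotation invariant vector space.

Let $\bm W$ be the difference between $\X$ and a rotated copy of $\X$. The pullback of $\X^\flat$ to $\partial\Omega$ is closed because $\curl\X$ is tangent, and rotations act trivially on the cohomology of $\partial\Omega$. So the pullback of $\bm W^\flat$ is exact, and $\bm W$ has a zero. Hence $\bm W=0$, that is, $\X$ is rotation invariant. An invariant tangent field vanishes at every boundary point on the axis, so $\bar\Omega$ does not meet the axis.

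The continuous field $\bP=\BS(\X)$ is invariant, and it is curl-free outside $\bar\Omega$. Thus $\bP\cdot\bm R$ is constant on the connected set $\R^3\setminus\bar\Omega$. Its value on the axis is zero, so it vanishes on $\partial\Omega$. In $\Omega$ the field $\X-\bP$ is an invariant gradient and hence orthogonal to $\bm R$. We conclude that $\psi:=\X\cdot\bm R$ vanishes on $\partial\Omega$.

Let $\Sigma\subset\{r>0\}$ be the cross section of $\Omega$ in cylindrical coordinates $(r,\phi,z)$. The equation $\curl\X=\X$ gives
\[
\X=\frac1r\big(-\psi_z\,e_r+\psi\,e_\phi+\psi_r\,e_z\big),\qquad\psi_{rr}-\frac{\psi_r}{r}+\psi_{zz}+\psi=0 .
\]
So $u:=\psi/r^2$ satisfies
\[
u_{rr}+\frac3ru_r+u_{zz}+u=0\text{ in }\Sigma,\qquad u=0\text{ and }r|\nabla u|=c\text{ on }\partial\Sigma .
\]

\textit{Two integral identities.} We integrate with respect to $dr\,dz$. Multiplying the equation by $ru$ and using $\int_\Sigma uu_r=0$, we obtain
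\[
\int_\Sigma r\,(|\nabla u|^2-u^2)=0 .
\]
Multiplying it by $r^2u_r$ gives the Rellich type identity
\[
\frac12\oint_{\partial\Sigma}r^2|\nabla u|^2\,\mathcal N_r+\int_\Sigma r\,(|\nabla u|^2-u^2)+\int_\Sigma r\,u_r^2=0 .
\]
The boundary term equals $\frac12c^2\oint_{\partial\Sigma}\mathcal N_r=0$. Hence $u_r=0$ in $\Sigma$. Since $u$ vanishes on $\partial\Sigma$, it vanishes identically, and so does $\X$. This is a contradiction. $\square$

\end{document}
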